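\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\noindent{\sc Proof. }}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Uniform convexity of the free energy for non-convex gradient models: sharp conditions and an affine piece}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study lattice gradient models with potential $V_0+g$, where $0<C_1\le V_0''\le C_2$. We show that the surface tension is uniformly convex, with modulus $C_1/2$, as soon as $\beta\osc g\le cC_1/(dC_2)$. No regularity of $g$ is needed, and for $d\ge4$ the condition is optimal up to the absolute constant $c$. Among all semiconvex potentials we characterize those whose surface tension is uniformly convex at high temperature. Finally, for every $d\ge2$ we exhibit a smooth even potential whose surface tension is affine on a segment.
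\end{abstract}

\section{Introduction}

A gradient model represents an interface in $\RR^{d+1}$ by a height function $\phi:\ZZ^d\to\RR$. We fix locally bounded measurable potentials $V^1,\dots,V^d$ with $\liminf_{|s|\to\infty}V^i(s)/s^2>0$. For a bond $b=(x,x+e_i)$ and a tilt $u\in\RR^d$ we write $\nabla_b\phi=\phi(x+e_i)-\phi(x)$, $V_b=V^i$ and $u_b=u_i$. Let $\Lambda_M=\{1,\dots,M\}^d$, let $\partial\Lambda_M$ be its outer boundary, and let $E_M$ be the set of bonds meeting $\Lambda_M$. At inverse temperature $\beta>0$, the partition function with boundary condition $\psi$ is
$$Z_M[\psi]=\int\exp\Big(-\beta\sum_{b\in E_M}V_b(\nabla_b\phi)\Big)\prod_{x\in\Lambda_M}\rmd\phi(x),\qquad\phi=\psi\text{ on }\partial\Lambda_M.$$
With $\psi_u(x)=u\cdot x$ and $Z_M(u)=Z_M[\psi_u]$, the surface tension is
$$\sigma(u)=\limsup_{M\to\infty}-\frac{1}{\beta M^d}\log Z_M(u).$$
We write $D^2\sigma\ge m$ if $\sigma(u)-\frac m2|u|^2$ is convex. If this holds for some $m>0$, we call $\sigma$ \emph{uniformly convex}. This property enters the hydrodynamic limit \cite{FS,DNV} and the large deviation theory \cite{DGI} of the model.

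For $C_1\le V''\le C_2$, uniform convexity goes back to \cite{FS,DGI}. Strict convexity for more general convex potentials is proved in \cite{Sh,Da}. Cotar, Deuschel and M\"uller \cite{CDM} treated non-convex potentials $V=V_0+g$ with $C_1\le V_0''\le C_2$ and $-C_0\le g''\le0$, assuming
\begin{equation}\label{cdm}
\frac4\pi\Big(\frac{12d\bar C\beta}{C_1}\Big)^{1/2}\|g''\|_{L^1}\le\frac12,\qquad\bar C=\max\Big(\frac{C_0}{C_1},\frac{C_2}{C_1}-1,1\Big).
\end{equation}
Cotar and Deuschel \cite{CD} removed the dependence on $C_0$. They obtained strict convexity for $g\in C^2$ with $g''\le0$ and, for some $q\ge1$,
\begin{equation}\label{cd}
\|g''\|_{L^q}<\tfrac12C_1(C_1/C_2)^{1/2}(2d\beta C_2)^{-1/(2q)}.
\end{equation}
To our knowledge this is the best high temperature result so far; see the account in \cite{BCS}. Low temperatures and small tilts are treated in \cite{AKM,ABKM}. For a mixture of two Gaussians, Biskup and Koteck\'y \cite{BK} found two ergodic gradient Gibbs measures with zero tilt. The recent results of \cite{BCS} hold at every temperature, but concern the scaling limit at zero tilt.

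The objective of this paper is to find the true extent of the convex regime. We show that the size of $g$ itself is what matters, rather than that of its derivatives, and we determine the admissible size. We then show that the bound $V_0''\le C_2$ cannot be dropped, and classify the semiconvex potentials for which $\sigma$ is uniformly convex. Lastly we show that at moderate temperature even strict convexity can fail. We know of no earlier proof of this for a finite nearest neighbour potential on $\RR$.

As in \cite{CDM}, convexity is gained by one integration. We integrate over a small noise that is independent from site to site, and control the result by a cluster expansion. Every term of the expansion is invariant under constant shifts of the field, so the error is of gradient type. Related smoothing and coarse-graining steps are used for logarithmic Sobolev inequalities in \cite{BB,GOVW}. The affine piece comes from the order--disorder mechanism of \cite{BK} and a forbidden gap argument in the spirit of \cite{BK2}. A tilt destroys reflection positivity in its own direction, and we replace the missing reflections by a supermultiplicativity argument for slabs.

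\section{Main results and outline of the proof}

We consider potentials
\begin{equation}\label{H}
V^i=V_0^i+g^i,\qquad V_0^i\in C^{1,1}(\RR),\qquad0<C_1\le(V_0^i)''\le C_2\ \text{ a.e.},
\end{equation}
and put $\kappa=C_2/C_1$ and $\osc g=\sup g-\inf g$. On the torus $\TT_M^d=(\ZZ/M\ZZ)^d$, $M\ge2$, the Hamiltonian and the free energy are
$$H(u,\phi)=\sum_bV_b(u_b+\nabla_b\phi),\qquad f_M(u)=-\frac1\beta\log\int_{\{\phi(0)=0\}}e^{-\beta H(u,\phi)}\rmd\phi.$$

\begin{thm}\label{main}
Assume \eqref{H} with measurable functions $g^i$ satisfying
\begin{equation}\label{small}
\beta\osc g^i\le2^{-24}\,\frac{C_1}{d\,C_2},\qquad i=1,\dots,d.
\end{equation}
Then $\sigma=\lim_{M\to\infty}M^{-d}f_M$ and $D^2\sigma\ge C_1/2$ on $\RR^d$.
\end{thm}

\begin{rem}\normalfont
Unbounded perturbations are covered as well. Let $r=(d\beta C_2)^{-1/2}$, and suppose that each $g=g^i$ satisfies
\begin{equation}\label{second}
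\Omega(r):=\sup_{s\in\RR,\,|y|\le r}|g(s+y)+g(s-y)-2g(s)|\le2^{-26}C_1r^2.
\end{equation}
The convolution $g_1$ of $g$ with $r^{-2}(r-|y|)_+$ satisfies $|g_1''|\le\Omega(r)/r^2$ and $\osc(g-g_1)\le\Omega(r)$. Theorem~\ref{main}, applied to $(V_0+g_1)+(g-g_1)$ with constants $C_1/2$ and $2C_2$, gives $D^2\sigma\ge C_1/4$. So any $g$ with $\Omega(r)=o(r^2)$ as $r\to\infty$ is admissible at small $\beta$. Since $\Omega(r)\le r^{2-1/q}\|g''\|_{L^q}$, it also suffices that $\|g''\|_{L^q}\le2^{-26}C_1(d\beta C_2)^{-1/(2q)}$. Up to an absolute constant, this improves \eqref{cd} by the factor $\sqrt\kappa$.
\end{rem}

For Lipschitz perturbations we obtain better constants, and an estimate on every torus.

\begin{thm}\label{lip}
Assume \eqref{H}, and let each $g^i$, after subtraction of a linear function, have Lipschitz constant at most $B$. Put $\delta=B\sqrt{2d\beta C_2}/C_1$. If $\delta\le1/3$, then
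$$D^2f_M\ge(1-\delta-6\delta^2)\,C_1M^d\qquad\text{for all }M\ge2.$$
In particular $D^2f_M\ge\frac12C_1M^d$ if $\delta\le1/5$.
\end{thm}

One can take $B=\frac12\max_i\|(g^i)''\|_{L^1}$. As $\kappa\le2\bar C$, condition \eqref{cdm} then gives $\delta\le\pi/(16\sqrt3)<1/5$, while \eqref{cd} with $q=1$ gives $\delta<1/4$. Thus Theorem~\ref{lip} contains both results, constants included.

The next theorem shows that for $d\ge4$ only the number $2^{-24}$ in \eqref{small} can be improved.

\begin{thm}\label{sharp}
Let $\rho_2=\kappa^{-1/2}$, $\rho_3=\kappa^{-1}\log(1+\kappa)$, and $\rho_d=(d\kappa)^{-1}$ for $d\ge4$. There is an absolute constant $C$ with the following property. For all $d\ge2$, $\kappa\ge1$ and $\eps>0$ there are potentials \eqref{H} with $C_1=1$, $C_2=\kappa$ and $\osc g^i\le\eps$ for which, at $\beta=1$, the bound $D^2\sigma\ge m$ forces $m\le C\rho_d/\eps$.
\end{thm}

We now drop the upper bound on the second derivative. The hypothesis below holds whenever $V''\ge-C_0$, and also for every continuous bounded perturbation of a convex potential.

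\begin{thm}\label{class}
Let $d\ge2$ and $V^1=\dots=V^d=V$ be continuous. Suppose that for some $C_0\ge0$ the function $V(s)+\frac12C_0s^2$ differs from a convex function by a bounded one. The following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma$ is uniformly convex for some $\beta>0$;
\item[(ii)] $\sigma$ is uniformly convex for all sufficiently small $\beta$;
\item[(iii)] $V$ is uniformly convex, or $V$ has the form \eqref{H} with $g$ bounded.
\end{enumerate}
\end{thm}

Finally, strict convexity does not extend to all temperatures.

\begin{thm}\label{flat}
For every $d\ge2$ there is $L>1$ such that the following holds for all large $k$. Let $\beta=1$ and $V^1=\dots=V^d=V$, where
\begin{equation}\label{bk}
e^{-V(s)}=e^{-s^2/2}+\lambda e^{-ks^2/2},\qquad\lambda=Lk^{1/(2d)}.
\end{equation}
Then $s\mapsto\sigma(se_d)$ is affine on $[\frac12,1]$ or on $[1,\frac32]$.
\end{thm}

\begin{rem}\normalfont
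The potential \eqref{bk} is of the type studied in \cite{BK}. It is a bounded perturbation of $s^2/2$, so Theorem~\ref{main} applies to it at small $\beta$. The introduction of \cite{CDM} mentions, without proof, a loss of strict convexity at $u=0$. However, choosing one of the two Gaussians on each bond and completing the square gives $\sigma(u)\ge\sigma(0)+\frac12|u|^2$. The affine piece therefore has to lie away from the origin.
\end{rem}

\begin{rem}\normalfont
We do not determine the optimal dependence on $\kappa$ in \eqref{small} for $d=2,3$. Also, Theorems~\ref{sharp} and~\ref{class} concern the modulus of convexity. They do not assert the existence of affine pieces.
\end{rem}

\subsection*{Outline of the proof for Theorem~\ref{main}}

\subsubsection*{Step 1: Scaling}
Replace $V(s)$ by $\beta V(s/\sqrt{\beta C_1})$, and multiply $\phi$ and $u$ by $\sqrt{\beta C_1}$. This reduces Theorems~\ref{main} and~\ref{lip} to the case $\beta=C_1=1$, $C_2=\kappa$. After adding constants to the potentials, \eqref{small} reads
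\begin{equation}\label{par}
0\le g^i\le\eps:=2^{-11}t,\qquad\text{where}\quad t=\theta/\kappa,\quad\theta=2^{-13}/d.
\end{equation}

\subsubsection*{Step 2: Smoothing}
On a finite subgraph of $\ZZ^d$, let $\zeta(x)$ be independent standard Gaussian variables and define the smooth function
\begin{equation}\label{HH}
\HH(\psi)=-\log\EE\exp\Big(-\sum_bV_b\big(\nabla_b\psi+\sqrt t\,\nabla_b\zeta\big)\Big).
\end{equation}
In Section~3 we prove that $D^2\HH(\psi)(a,a)\ge\frac12\|\nabla a\|^2$, where $\|\nabla a\|^2=\sum_b(\nabla_ba)^2$.

\subsubsection*{Step 3: Integration of the smoothed field}
By Pr\'ekopa's theorem \cite{Pr}, marginals of log-concave functions are log-concave. Hence the model with Hamiltonian $\HH$ has a uniformly convex free energy. In Section~4 we check that it differs from the original model only by a boundary term.

\section{Consequence of the cluster expansion}

We use the Koteck\'y--Preiss criterion \cite{KP} in the form given in \cite[Chapter 5]{FV}.

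\begin{lemma}\label{kp}
Consider a finite set of polymers with a symmetric and reflexive incompatibility relation $\not\sim$. Let $\Xi$ be the sum of $\prod w_T$ over all families of pairwise compatible polymers. Suppose that $|w_T|\le\hat w_T$, and that $\sum_{T'\not\sim T}\hat w_{T'}e^{\alpha(T')}\le\alpha(T)$ for all $T$ and some function $\alpha>0$. Then
$$\log\Xi=\sum_{n\ge1}\frac1{n!}\sum_{T_1,\dots,T_n}\varphi(T_1,\dots,T_n)\prod_{j=1}^nw_{T_j}.$$
The coefficients $\varphi$ are symmetric, do not depend on the weights, and vanish unless the incompatibility graph of $T_1,\dots,T_n$ is connected. For every $T_1$,
\begin{equation}\label{kpb}
\sum_{n\ge1}\frac1{(n-1)!}\sum_{T_2,\dots,T_n}|\varphi(T_1,\dots,T_n)|\prod_{j=2}^n\hat w_{T_j}\le e^{\alpha(T_1)}.
\end{equation}
\end{lemma}

\begin{lemma}\label{smooth}
Assume \eqref{H} with $C_1=1$, and \eqref{par}. Then $D^2\HH(\psi)(a,a)\ge\frac12\|\nabla a\|^2$ for all $\psi$ and $a$.
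\end{lemma}

\begin{pf}
Let $\HH_0$ be the function \eqref{HH} for $g=0$. Up to a constant factor, $e^{-\HH_0(\psi)}$ is the integral over $\phi$ of $e^{-J(\phi,\psi)}$, where
$$J(\phi,\psi)=\sum_bV_{0,b}(\nabla_b\phi)+\frac1{2t}|\phi-\psi|^2.$$
For any $a,a'$ we have $\|\nabla a\|\le\|\nabla a'\|+\sqrt{4d}\,|a-a'|$, and hence $\|\nabla a\|^2\le(1+4dt)(\|\nabla a'\|^2+|a-a'|^2/t)$. Thus $J-\frac38\|\nabla\psi\|^2$ is jointly convex. Pr\'ekopa's theorem gives $D^2\HH_0(a,a)\ge\frac34\|\nabla a\|^2$. In view of \eqref{par}, it remains to prove
\begin{equation}\label{err}
t\,|D^2(\HH-\HH_0)(\psi)(a,a)|\le2^9\eps\|\nabla a\|^2.
\end{equation}

\emph{Polymer representation.} Fix $\psi$, let $\phi^*$ minimize $J(\cdot,\psi)$, and put $s_b=\nabla_b\phi^*$. Define
\begin{align*}
W_b(s)&=V_{0,b}(s_b+\sqrt ts)-V_{0,b}(s_b)-V_{0,b}'(s_b)\sqrt ts\ \in[0,\theta s^2/2],\\
f_b(s)&=e^{-W_b(s)}\big(1+\lambda(e^{-g_b(s_b+\sqrt ts)}-1)\big)-1,\\
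\Xi(h,\lambda)&=\int\prod_b\big(1+f_b(\nabla_b\zeta)\big)\prod_x\frac{e^{-(\zeta(x)-h(x))^2/2}}{\sqrt{2\pi}}\rmd\zeta(x).
\end{align*}
Substitute $\phi=\phi^*+\sqrt t\zeta$ in the integrals defining $\HH$ and $\HH_0$. The terms linear in $\zeta$ cancel by the minimality of $\phi^*$, and we get
\begin{equation}\label{diff}
(\HH-\HH_0)(\psi+\sqrt th)=\log\Xi(h,0)-\log\Xi(h,1).
\end{equation}
For each nonempty connected set $X$ of bonds choose a spanning tree $T(X)$. The polymers are the trees $T$ with $|T|\ge1$ bonds. Two of them are compatible if their vertex sets $v(T)$ are disjoint. Expanding the product over $b$ writes $\Xi$ as in Lemma~\ref{kp}, where $w_T(h,\lambda)$ is the Gaussian integral of $\sum_{X:T(X)=T}\prod_{b\in X}f_b(\nabla_b\zeta)$.

The weight $w_T$ is entire in $(h,\lambda)$ and depends only on the restriction of $h$ to $v(T)$. It is unchanged when a constant is added to $h$. For real $h$ this is a change of variables, and for complex $h$ it follows by analyticity.

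\emph{Bounds on the weights.} Let $h,\lambda$ be complex, with $|h(x)|\le1$ on $v(T)$ and $|\lambda|\le\theta/\eps$. Put $q_x=1+\zeta(x)^2$. For a bond $b=(x,y)$,
$$|f_b(\nabla_b\zeta)|\le\theta\big(1+\tfrac12(\nabla_b\zeta)^2\big)\le\theta\min(q_xq_y,\,q_x+q_y).$$
We use the first bound on the bonds of $T$, and $1+|f_b|\le e^{\theta(q_x+q_y)}$ on the other bonds within $v(T)$. Since $|e^{-(s-h(x))^2/2}|\le e^{1/2-s^2/4}$, this gives
$$|w_T|\le\bar w_T:=\theta^{|T|}\prod_{x\in v(T)}\int q^{\deg_Tx}e^{2d\theta q}\rmd\nu,\qquad q=1+s^2,\quad\rmd\nu=\frac{e^{1/2-s^2/4}}{\sqrt{2\pi}}\rmd s.$$
We claim that for every bond $b$
\begin{equation}\label{trees}
\sum_{T\ni b}3^{|v(T)|}\bar w_T\le2^{10}\theta.
\end{equation}
Deleting $b$ leaves two rooted trees. In these, each bond has weight $\theta$ and a vertex with $j$ children has weight $3\int q^{j+1}e^{2d\theta q}\rmd\nu$. Let $R_n$ be the maximum over the root of the total weight of rooted trees of depth less than $n$. Then $R_0=0$ and
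$$R_{n+1}\le3\int q\,e^{2d\theta q}(1+\theta R_nq)^{2d}\rmd\nu\le3\int q\,e^{2d\theta(1+R_n)q}\rmd\nu.$$
If $R_n\le32$, the right side is at most $3\int qe^{q/16}\rmd\nu=11e^{9/16}\sqrt{8/3}<32$. This proves \eqref{trees}.

Put $\hat w_T=2^{|T|}\bar w_T$ and $\alpha(T)=|v(T)|\log\frac32$. Then $\hat w_Te^{\alpha(T)}\le3^{|v(T)|}\bar w_T$. Since $2d\cdot2^{10}\theta=\frac14<\log\frac32$, Lemma~\ref{kp} applies.

\emph{Second derivatives.} Let $T_1,\dots,T_n$ have a connected union. Put $N=\sum_j|T_j|$, and let $\omega$ be the oscillation of $a$ on the union. By Cauchy--Schwarz along a path,
$$\omega^2\le N\sum_j\sum_{b\in T_j}(\nabla_ba)^2\le2^{N-1}\sum_j\sum_{b\in T_j}(\nabla_ba)^2.$$
The function $F(z,\lambda)=\prod_jw_{T_j}(za,\lambda)$ is unchanged if we subtract a constant from $a$. Hence $|F|\le\prod_j\bar w_{T_j}$ for $|z|\le2/\omega$ and $|\lambda|\le\theta/\eps$. (If $\omega=0$, then $F$ does not depend on $z$.) Cauchy's estimate in $z$ and the Schwarz lemma in $\lambda$ give
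$$|\partial_z^2F(0,1)-\partial_z^2F(0,0)|\le\frac\eps\theta\,\omega^2\prod_j\bar w_{T_j}\le\frac\eps{2\theta}\Big(\prod_j\hat w_{T_j}\Big)\sum_j\sum_{b\in T_j}(\nabla_ba)^2.$$
The series for $\log\Xi(za,\lambda)$ converges uniformly for small complex $z$, so it can be differentiated term by term. By \eqref{diff}, the symmetry of $\varphi$, \eqref{kpb} and \eqref{trees}, the left side of \eqref{err} is at most
$$\frac\eps{2\theta}\sum_b(\nabla_ba)^2\sum_{T\ni b}\hat w_Te^{\alpha(T)}\le2^9\eps\|\nabla a\|^2.$$
\end{pf}

\section{Proof of Theorems~\ref{main} and~\ref{lip}}

We start with some standard comparisons of boundary conditions. They need no smallness of $g$, and will be used again in Section~6.

\begin{lemma}\label{pin}
Assume \eqref{H} with bounded $g^i$, and let $\beta=1$. There is a constant $C$, independent of $u$, such that the following hold.
\begin{enumerate}
\item[(a)] Freezing the heights at $n$ sites at arbitrary values, instead of integrating over them, multiplies a partition function by at most $e^{Cn}$.
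\item[(b)] Let $\TT$ be a rectangular torus and $S$ the set of its sites with a vanishing coordinate. Let $Z_\TT(u,\xi)$ be the integral of $e^{-H(u,\phi)}$ with $\phi=\xi$ on $S$. Then $Z_\TT(u,\xi)\le\exp(-|\TT|\sigma(u)+C|S|)$ for all $\xi$.
\item[(c)] The upper limit defining $\sigma$ is a limit, it equals $\lim M^{-d}f_M$, and $s\mapsto\sigma(se_d)$ is convex.
\end{enumerate}
\end{lemma}

\begin{pf}
For a centred random variable $Y$ we have
\begin{equation}\label{jen}
\EE V^i(s+Y)\le V^i(s)+\tfrac12C_2\EE Y^2+\osc g^i.
\end{equation}
To get (a), restrict the $n$ heights to unit intervals centred at the frozen values and apply Jensen's inequality.

For (b), extend $S$ and $\xi$ periodically. In $\Lambda_R$, freeze $\phi=\psi_u+\xi$ on $S$, and freeze $\phi=\psi_u$ inside the cells that do not fit into $\Lambda_R$. By (a),
$$\log Z_R(u)\ge\frac{R^d}{|\TT|}\big(\log Z_\TT(u,\xi)-C|S|\big)-O(R^{d-1}).$$
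Now let $R\to\infty$.

For $\TT=\TT_{M+1}^d$ we have $Z_\TT(u,0)=Z_M(u)e^{O(M^{d-1})}$. So (b) shows that the limit exists, and (a) shows that $\limsup M^{-d}f_M\le\sigma$. For the opposite inequality, integrate (b) over $\{\xi(0)=0,\ \max|\xi|\le M^{d+1}\}$, a set of volume $e^{o(M^d)}$. Outside this set some gradient exceeds $M^d/d$, so the remaining contribution is at most $\exp(O(M^d)-cM^{2d})$.

Finally, let $\TT$ have sides $M+1,\dots,M+1,2M+2$, and let $\xi(x)=h\min(x_d,2M+2-x_d)$. Freezing also the plane $x_d=M+1$ gives
$$Z_\TT(u,\xi)\ge Z_M(u+he_d)\,Z_M(u-he_d)\,e^{-O(M^{d-1})}.$$
By (b), $2\sigma(u)\le\sigma(u+he_d)+\sigma(u-he_d)$. Since $\sigma$ is locally bounded, convexity follows.
\end{pf}

\subsubsection*{Proof of Theorem~\ref{main}}
Define $\HH$ on the graph with bond set $E_M$. Put $\tilde Z_M(u)=\int e^{-\HH(\psi_u+\phi)}\rmd\phi$, where $\phi$ vanishes on $\partial\Lambda_M$. For such $\phi$,
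$$\|\nabla(\psi_u+\phi)\|^2=(M+1)M^{d-1}|u|^2+\|\nabla\phi\|^2.$$
By Lemma~\ref{smooth} and Pr\'ekopa's theorem, $-\log\tilde Z_M(u)-\frac14M^d|u|^2$ is convex.

The integration over $\phi$ absorbs the noise inside $\Lambda_M$, so $\tilde Z_M(u)=\EE Z_M[\psi_u+\sqrt t\zeta]$. Jensen's inequality and \eqref{jen} give $\tilde Z_M(u)\ge Z_M(u)e^{-O(M^{d-1})}$.

Conversely, in the box $\{0,\dots,M+1\}^d$ freeze the sites of $\partial\Lambda_M$ at $\psi_u+\sqrt t\zeta$, and the other sites outside $\Lambda_M$ at $\psi_u$. Since $V^i(u_i+y)\le C(u)+\kappa y^2$, the bonds outside $E_M$ have total energy at most $O(M^{d-1})+4d\theta\sum_{x\in\partial\Lambda_M}\zeta(x)^2$. As $4d\theta<\frac12$, Lemma~\ref{pin}(a) yields $\tilde Z_M(u)\le Z_{M+2}(u)e^{O(M^{d-1})}$.

By Lemma~\ref{pin}(c), $-M^{-d}\log\tilde Z_M\to\sigma$ pointwise. Hence $\sigma-\frac14|u|^2$ is convex.\hfill$\Box$

\subsubsection*{Proof of Theorem~\ref{lip}}
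We keep the Hilbert--Schmidt term in the Helffer--Sj\"ostrand formula, which is discarded in \cite{CDM}. This term is exploited for spin systems in \cite{He,Le}.

Let $\beta=C_1=1$. A linear term in $g^i$ adds an affine function to $f_M$. After mollifying, we may therefore assume that all potentials are smooth with bounded second derivative, and that $|(g^i)'|\le B$. We work on the Euclidean space of fields with mean zero, and extend functions on it so that they are invariant under constant shifts. Write $\la\cdot\ra$ for the Gibbs expectation, $\|\cdot\|_2$ for its $L^2$ norm, and $\partial_x=\partial/\partial\phi(x)$. For $G=\sum_b\dot u_bV_b'$,
$$\operatorname{var}G=\sup_{K\in C_c^\infty}\big\la2(DG,DK)-(DK,D^2H\,DK)-\|D^2K\|_{HS}^2\big\ra.$$
This needs no convexity. Indeed, with $\mathcal L=\Delta-DH\cdot D$, the expectation equals $\la-2G\mathcal LK-(\mathcal LK)^2\ra$. The functions $\mathcal LK$ are dense among the centred functions in $L^2$, because an $L^2$ solution of $\mathcal Lf=0$ is constant by Caccioppoli's inequality.

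Put $F_b=\dot u_b-\nabla_b(DK)$. We have $D^2f_M(\dot u,\dot u)=\la\sum_bV_b''\dot u_b^2\ra-\operatorname{var}G$ and $\sum_{b,x}(\partial_xF_b)^2\le4d\|D^2K\|_{HS}^2$. Therefore
\begin{equation}\label{hs}
D^2f_M(\dot u,\dot u)\ge\inf_K\sum_b\Big\la(1+g_b'')F_b^2+\frac1{4d}\sum_{x\in b}(\partial_xF_b)^2\Big\ra.
\end{equation}
Fix $b$ and $x\in b$, and write $F=F_b$. Decompose $\partial_xH=h+h_1$, where $h$ comes from $V_0$. Then $\partial_xh\le2d\kappa$ and $|h_1|\le2dB$. Integration by parts gives $\la h(h+h_1)F^2\ra=\la F^2\partial_xh+2hF\partial_xF\ra$, whence
$$\|hF\|_2\le(\sqrt{2d\kappa}+2dB)\|F\|_2+2\|\partial_xF\|_2.$$
A second integration by parts yields
\begin{align*}
|\la g_b''F^2\ra|&=|\la g_b'(2F\partial_xF-F^2\partial_xH)\ra|\le B\|F\|_2\big(4\|\partial_xF\|_2+(\sqrt{2d\kappa}+4dB)\|F\|_2\big)\\
&\le\frac1{2d}\|\partial_xF\|_2^2+(B\sqrt{2d\kappa}+12dB^2)\|F\|_2^2.
\end{align*}
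The last bracket is at most $\delta+6\delta^2$. We average over the two endpoints of $b$ and insert the result in \eqref{hs}. Gradients on the torus are orthogonal to constant tilts, so $\sum_bF_b^2\ge M^d|\dot u|^2$, and the theorem follows.\hfill$\Box$

\section{Proof of Theorems~\ref{sharp} and~\ref{class}}

\subsubsection*{Proof of Theorem~\ref{sharp}}
Take $V^i(s)=\kappa s^2/2$ for $i<d$, and
$$V^d(s)=\tfrac12s^2-\min(\tfrac12s^2,\eps).$$
With $h=\sqrt\eps$ we have $V^d\ge0$ and $V^d(\pm h+y)\le y^2$. Hence $Z_M(0)$ is at most the Gaussian partition function with $V^d$ replaced by $0$. Likewise $Z_M(\pm he_d)$ is at least the one with $V^d(y)$ replaced by $y^2$, at zero tilt.

The one-dimensional Dirichlet Laplacian has eigenvalues $\omega(\pi j/(M+1))$, $1\le j\le M$, where $\omega(p)=2-2\cos p$. Their average is $2$. Comparing the two determinants, and using the concavity of the logarithm in the last direction, we get
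$$m\eps\le\sigma(he_d)+\sigma(-he_d)-2\sigma(0)\le\int_{[0,\pi]^{d-1}}\log\Big(1+\frac4{\kappa\sum_{i<d}\omega(p_i)}\Big)\frac{\rmd p}{\pi^{d-1}}.$$
For $d=2,3$ the integral is at most $C\rho_d$, because $\omega(p)\ge4p^2/\pi^2$. For $d\ge4$ use $\log(1+y)\le y$. By convexity, $(\sum_{i<d}\omega(p_i))^{-1}$ is at most $3/(d-1)$ times the average of $(\omega(p_i)+\omega(p_j)+\omega(p_l))^{-1}$ over triples of distinct indices, and this function is integrable.\hfill$\Box$

\subsubsection*{Proof of Theorem~\ref{class}}
If $V$ is uniformly convex, then Pr\'ekopa's theorem gives $D^2\sigma\ge m>0$ at every $\beta$. Together with Theorem~\ref{main}, this shows that (iii) implies (ii). Clearly (ii) implies (i).

Assume now that $D^2\sigma\ge m>0$ at some $\beta$, and put $\Sigma(s)=\sigma(se_d)$. Constants may depend on $V$, $d$, $\beta$ and $m$. Let $\tilde V$ be at bounded distance from $V$, with $\tilde V+\frac12C_0s^2$ convex. Let $F$ be the convex envelope of $\tilde V$, and let $Y$ have density $(1-|y|)_+$. For $0<w\le1$,
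\begin{equation}\label{two}
F(s)-C\le\Sigma(s)\le\EE\tilde V(s+wY)+\beta^{-1}\log(1/w)+C.
\end{equation}
For the lower bound, apply Jensen's inequality to $F$ along the lines in direction $e_d$, integrate along the lines in direction $e_1$, and bound $V$ by its minimum on the other bonds. For the upper bound, restrict $\phi-\psi_{se_d}$ to $[-w/2,w/2]^{\Lambda_M}$ and apply Jensen's inequality.

\emph{Step 1: $V-F$ is bounded.} Let $(a,b)$ be a component of $\{\tilde V>F\}$. On it $F$ is affine, and $\tilde V(s)-F(s)\le\frac12C_0(s-a)(b-s)$. If $b-a\ge2$, use \eqref{two} with $w=1/(b-a)$ at the points $a+w$ and $b-w$, and use its lower bound at their midpoint. This gives
$$m\big(\tfrac12(b-a)-w\big)^2\le C+2\beta^{-1}\log(b-a).$$
So the components have bounded length, and $\tilde V-F$ is bounded.

\emph{Step 2: Bounded second differences.} Suppose that $F(s+1)+F(s-1)-2F(s)$ is bounded. Then \eqref{two} with $w=1$ shows that $\Sigma-V$ is bounded. Hence $\Sigma(s+1)+\Sigma(s-1)-2\Sigma(s)$ lies in an interval $[m,C_2]$. This quantity is the second derivative of $V_0(s)=\EE\Sigma(s+Y)$, and $0\le V_0-\Sigma\le C_2$. So $V$ has the form \eqref{H} with $g$ bounded.

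\emph{Step 3: Unbounded second differences.} In the remaining case we show that $V$ is uniformly convex. The idea is that a suitable tilt makes the lines in direction $e_1$ rigid.

For each $n$ there is an interval of length $1/n$ over which the right derivative of $F$ increases by at least $2n^2$. Choose $\tau_n$ so that $F(s)-\tau_ns$ has slope at most $-n^2$ to the left of this interval, and at least $n^2$ to its right. Let $J_n$ be the concentric interval of length $3/n$. Let $\nu_n$ be the probability measure with density $I_n^{-1}e^{-\beta(V(s)-\tau_ns)}$. A shift by $1/n$ away from the smaller interval raises $F(s)-\tau_ns$ by at least $n$. By Step 1, $\nu_n(\RR\setminus J_n)\le Ce^{-\beta n}$.

Let $v_n$ be the mean of $\nu_n(\cdot\,|J_n)$, let $c_n=\tau_nv_n-\beta^{-1}\log I_n$, and let $s_*$ be a minimizer of $V$. Put
$$u=(v_n,s_*,\dots,s_*,s),\qquad\Sigma_n(s)=\sigma(u)-c_n-(d-2)V(s_*).$$
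On a line in direction $e_1$, the $M+1$ gradients have sum $(M+1)v_n$. Their weight is therefore $e^{-\beta c_n(M+1)}$ times the product of their $\nu_n$-densities. This density is bounded. Applying Jensen's inequality in direction $e_d$ to the convex envelope $V^{**}$ of $V$, we obtain $\Sigma_n\ge V^{**}$.

For an upper bound, restrict all gradients in direction $e_1$ to $J_n$. By the local limit theorem for bounded densities, the integral over one line is then $e^{-\beta c_nM+o(M)}\nu_n(J_n)^M$. Under the normalized law, the increments of $\phi-\psi_u$ along the line are exchangeable, have sum zero, and are bounded by $3/n$.

Cut the increments into blocks of length $r=\lfloor\sqrt n\rfloor$, with one shorter block at the end, and put $D=3r/n$. The full blocks form two lists, those with negative sum and the others. Some interleaving of the two lists keeps the partial sums of blocks in $[-D,D]$. Indeed, step towards zero until one list is used up; the rest of the walk is then monotone and ends in $[-D,D]$. Given the lists, all interleavings are equally likely, and there are at most $2^{(M+1)/r}$ of them. So $|\phi-\psi_u|\le2D$ on the line with probability at least $2^{-(M+1)/r}$. Imposing this on every line gives
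$$\sigma(u)\le c_n+\sum_{i=2}^d\sup_{|y|\le4D}V(u_i+y)+\frac1\beta\Big(\frac{\log2}r-\log\nu_n(J_n)\Big).$$
Hence $V^{**}\le\limsup_n\Sigma_n\le V$. The function in the middle has second derivative at least $m$, so it equals $V^{**}$. Thus $V^{**}$ is uniformly convex and has no affine pieces, which forces $V=V^{**}$.\hfill$\Box$

\section{Proof of Theorem~\ref{flat}}

By Lemma~\ref{pin}, the even function $\Sigma(s)=\sigma(se_d)$ is convex. Let $\tau\ge0$ be a subgradient of $\Sigma$ at $1$. If the theorem fails, then
\begin{equation}\label{gap}
\sup_{|s-1|\ge1/2}\big(\tau s-\Sigma(s)\big)<\tau-\Sigma(1).
\end{equation}
We derive a contradiction by choosing first $L$, then $k$, and then a large power of two $M$. Constants $C_d,c_d$ depend only on $d$. Constants $C$ may also depend on $L$, but not on $k$ or $M$. The terms $o(\cdot)$ refer to $M\to\infty$ at fixed $k$.

Expanding \eqref{bk} gives each bond a label $\omega_b\in\{0,1\}$ and the weight $\lambda^{\omega_b}\exp(-\frac12k^{\omega_b}(\nabla_b\phi)^2)$. Bonds in direction $e_d$ are called \emph{vertical}, and receive the extra factor $e^{\tau\nabla_b\phi}$. A site has \emph{type} $\alpha$ if all its $2d$ bonds have label $\alpha$. Otherwise it is \emph{mixed}.

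\subsubsection*{Step 1: Slabs}
Let $A=M^{d-1}$. The slab of height $\ell\ge1$ is $\TT_M^{d-1}\times\{0,\dots,\ell\}$, with all its vertical bonds and with the horizontal bonds of the interior layers $1,\dots,\ell-1$. Let $Q_\ell^{\alpha\alpha'}(\varphi,\varphi')$ be its total weight when the bottom and top layers have heights $\varphi$ and $\varphi'$, and all bonds touching these layers have labels $\alpha$ and $\alpha'$ respectively. Identifying $a\in\RR$ with a constant function, put
$$\hat Q_\ell^{\alpha\alpha'}=\int_\RR Q_\ell^{\alpha\alpha'}(0,a)\rmd a,\qquad z_\ell^{\alpha\alpha'}=e^{-dA}\lambda^{-(\alpha+\alpha')A/2}\hat Q_\ell^{\alpha\alpha'}.$$
Then
\begin{equation}\label{super}
z_\ell^{\alpha\alpha'}=z_\ell^{\alpha'\alpha},\qquad z_{\ell+\ell'}^{\alpha\alpha''}\ge L^{d\alpha'A}\,z_\ell^{\alpha\alpha'}z_{\ell'}^{\alpha'\alpha''}.
\end{equation}
The identity follows from the map $\phi(x,j)\mapsto a-\phi(x,\ell-j)$, which preserves vertical gradients.

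For the inequality, require layer $\ell$ to be of type $\alpha'$ and to have heights $a'+\xi$, where $a'\in\RR$, $\xi(0)=0$ and $|\xi|\le\frac12k^{-\alpha'/2}$. Integrate over $\xi$, applying Jensen's inequality to the adjacent vertical bonds. Compared with two slabs that meet at the constant height $a'$, this contributes a factor of at least
$$\big(e^{-d}\lambda^{(d-1)\alpha'}k^{-\alpha'/2}\big)^A=\big(e^{-d}L^{d\alpha'}\lambda^{-\alpha'}\big)^A.$$
Integrating over $a'$ and $a$ proves \eqref{super}.

Define $p$ by $e^{pA}=\max(z_\ell^{\alpha\alpha'})^{1/\ell}$, where the maximum is over $\ell\le M$ and both labels. Among the maximizers choose one, $(N,\alpha,\alpha')$, with the largest height $N$. Then $N>M/2$, since otherwise $(2N,\alpha,\alpha)$ would be a maximizer by \eqref{super}. Thus
\begin{equation}\label{p}
z_N^{\alpha\alpha'}=e^{pAN},\qquad z_\ell^{\gamma\gamma'}\le e^{pA\ell}\quad\text{for all }\ell\le N\text{ and all }\gamma,\gamma'.
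\end{equation}
We have $z_1^{00}=e^{-dA}(2\pi/A)^{1/2}e^{A\tau^2/2}$ and $z_2^{11}\ge L^{dA}(z_1^{11})^2\ge L^{dA}e^{-2dA}\,2\pi/(kA)$. So for large $M$
\begin{equation}\label{plow}
e^p\ge c_d\max(e^{\tau^2/2},L^{d/2})\ge c_d\,e^{\tau^2/4}L^{d/4}.
\end{equation}
Let $\mu$ be the probability measure on labels, heights and $a$ whose normalization is $\hat Q_N^{\alpha\alpha'}$.

\subsubsection*{Step 2: The tilt concentrates}
We claim that the event $\mathcal E=\{|a/N-1|\le\frac12\}$ satisfies $\mu(\mathcal E)\to1$.

Identify the bottom and top layers, drop the restrictions on the labels, and add the missing horizontal bonds, whose weights are $1+\lambda\ge1$. Integrating Lemma~\ref{pin}(b) as in the proof of part (c) gives, locally uniformly in $s$,
$$Q_N^{\alpha\alpha'}(0,Ns)\le\exp\big(AN(\tau s-\Sigma(s))+o(M^d)\big).$$
Large $|s|$ are negligible. Indeed, the squares of the vertical gradients sum to at least $ANs^2$, so that $Q_N^{\alpha\alpha'}(0,Ns)\le\exp(AN(\tau s-s^2/4)+O(M^d))$ uniformly in $s$.

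For a lower bound, restrict to $a\in[N,N+1]$. Pack the interior of the slab with translates of $\Lambda_R$ separated by corridors, and freeze $\phi=\psi_{e_d}$ at the remaining $O(M^d/R+RM^{d-1})$ interior sites. Apply Lemma~\ref{pin}(a), and let $M\to\infty$ and then $R\to\infty$. This gives $\hat Q_N^{\alpha\alpha'}\ge\exp(AN(\tau-\Sigma(1))-o(M^d))$. The claim now follows from \eqref{gap}.

\subsubsection*{Step 3: Neither type can dominate}
Consider a slab of height $\ell\ge2$ with fixed labels, with bottom at height $0$ and top at the constant height $a$. Let $n(\omega)$ be the number of mixed interior sites. Let $D(\omega)$ be half the sum, over the interior sites, of the number of incident bonds with label $1$. Then $\lambda^{D(\omega)}$ is the power of $\lambda$ that remains after the normalization in $z$. With $\eta=1/(4d(d+1))$ we claim that
\begin{equation}\label{gauss}
\lambda^{D(\omega)}\int\exp\Big(-\frac14\sum_bk^{\omega_b}(\nabla_b\phi)^2\Big)\rmd\phi\rmd a\le C_d^{\ell A}L^{D(\omega)}k^{-\eta n(\omega)}.
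\end{equation}

Contract the top and the bottom to one vertex each. Choose a spanning tree that contains a maximal forest of $1$-bonds, with $r$ bonds say. Keeping only the tree bonds bounds the integral by $C_d^{\ell A}k^{-r/2}$. So it suffices to show that $r-D(\omega)/d\ge2\eta n(\omega)$.

For a cluster $\mathcal C$ of $1$-bonds, let $\partial\mathcal C$ count the pairs consisting of an interior site of $\mathcal C$ and an incident $0$-bond. It is at least the number of mixed sites in $\mathcal C$. Call $\mathcal C$ \emph{free} if it contains neither the top nor the bottom. Then $r$ is at least the number of interior sites minus the number of free clusters, so
$$r-\frac{D(\omega)}d\ge\sum_{\mathcal C}\Big(\frac{\partial\mathcal C}{2d}-\mathbf 1_{\{\mathcal C\text{ free}\}}\Big).$$
An isolated site contributes zero and is not mixed. Let $\mathcal C$ be free with at least two sites. It meets at least $2d-1$ coordinate lines, and each of them contributes at least $2$ to $\partial\mathcal C$ unless it lies in $\mathcal C$. In that exceptional case $\mathcal C$ meets $M$ vertical lines. Hence $\partial\mathcal C\ge\min(4d-2,2M)\ge2d+2$, and $\partial\mathcal C/(2d)-1\ge2\eta\,\partial\mathcal C$. Clusters that are not free contribute $\partial\mathcal C/(2d)\ge2\eta\,\partial\mathcal C$. This proves \eqref{gauss}.

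Now take $\ell=N$, and let $R(\omega)$ be the sum of $k^{-\omega_b}$ over the vertical bonds. On $\mathcal E$, Cauchy--Schwarz gives $\sum_bk^{\omega_b}(\nabla_b\phi)^2\ge(AN/2)^2/R(\omega)$. We use this for one half of the energy and \eqref{gauss} for the other half. By \eqref{p} and \eqref{plow}, for any set $\Omega$ of label configurations,
\begin{equation}\label{ld}
\mu(\mathcal E\cap\Omega)^{1/(AN)}\le C_d\max_{\omega\in\Omega}L^{\frac{D(\omega)}{AN}-\frac d4}\exp\Big(\frac{3\tau}2-\frac{\tau^2}4-\frac{AN}{16R(\omega)}\Big).
\end{equation}
Taking for $\Omega$ all configurations and using Step 2, we find that $\tau\le C$.

Let $\varrho_0,\varrho_1,\varrho_*$ be the fractions of interior sites that are of type $0$, of type $1$, and mixed. Let $0<\delta\le\frac18$, and note that $\frac32\tau-\frac14\tau^2\le\frac94$.

If $\varrho_0\ge1-\delta$, then $D(\omega)\le dAN/8$. We fix $L=L(d)$ so large that the right side of \eqref{ld} is then at most $\frac12$.

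If $\varrho_1\ge1-\delta$, then $R(\omega)\le AN(\delta+1/N+1/k)\le3\delta AN$ for large $k$ and $M$. We fix $\delta=\delta(d)$ so small that the right side of \eqref{ld} is again at most $\frac12$. Thus, for all large $k$,
\begin{equation}\label{nodom}
\mu\big(\max(\varrho_0,\varrho_1)\ge1-\delta\big)\to0\qquad\text{as }M\to\infty.
\end{equation}

\subsubsection*{Step 4: Mixed sites are rare}
We show that for every set $\Gamma$ of interior sites
\begin{equation}\label{pei}
\mu(\text{all sites of }\Gamma\text{ are mixed})\le(Ck^{-\eta})^{|\Gamma|}.
\end{equation}
Gaussian kernels are positive definite. So the weights are reflection positive with respect to the planes that bisect horizontal bonds, and the chessboard estimate \cite{FILS,Bi} holds in the horizontal directions:
\begin{equation}\label{chess}
\Big[\prod_xF_x\Big]\le\prod_x\Big[\prod_yF_x^y\Big]^{1/A},\qquad x,y\in\TT_M^{d-1}.
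\end{equation}
Here $[\cdot]$ denotes integration against the weights. The function $F_x\ge0$ depends on the heights in the column over $x$ and on the labels of the bonds meeting that column, and $F_x^y$ is its reflected copy in the column over $y$. The estimate holds for fixed $a$, and hence for $\mu$ by H\"older's inequality.

First let $F_x$ be the weight of the two boundary bonds of column $x$ in a slab. Then \eqref{chess} and H\"older's inequality give, for $Q=Q_\ell^{\gamma\gamma'}$ and all $\varphi,\varphi'$,
\begin{equation}\label{dom}
\int Q(\varphi,\varphi'+a)\rmd a\le\int\prod_xQ\big(0,\varphi'(x)-\varphi(x)+a\big)^{1/A}\rmd a\le\hat Q.
\end{equation}
For $\ell=1$ the first inequality is an identity. The bound \eqref{dom} also holds if $Q$ is restricted to one label configuration that is invariant under the reflections.

Next fix a nonempty set $I\subset\{1,\dots,N-1\}$. Consider the following event in one column: the bonds at the heights in $I$ have prescribed labels that make these sites mixed, and the interior sites of the column adjacent to $I$, but not in $I$, are not mixed. Let $\mathcal D$ be the intersection of all reflected copies of this event.

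Let $0=j_0<\dots<j_r=N$ list $0$, $N$ and the heights outside $I$ that are adjacent to $I$. Then $r\le2|I|+1$. On $\mathcal D$, each layer $j_i$ with $0<i<r$ has a single prescribed type $\gamma$. Write its heights as a constant plus $\xi$, with $\xi(0)=0$. We integrate over the constants using \eqref{dom}. The integral of the horizontal weights of the layer over $\xi$ is at most
$$\lambda^{\gamma(d-1)A}(2\pi k^{-\gamma})^{(A-1)/2}\le(C\lambda^{-\gamma})^A$$
for large $M$. These powers of $\lambda$ match the normalization of $z$. Hence
$$\mu(\mathcal D)\le C^{rA}e^{-pAN}\prod_{i=1}^rz^{(i)},$$
where $z^{(i)}$ is the normalized weight of the slab between $j_{i-1}$ and $j_i$. Let $\ell=j_i-j_{i-1}$ be its height. If the slab contains no height of $I$, then $z^{(i)}\le e^{pA\ell}$ by \eqref{p}. Otherwise its labels are fixed and all its interior sites are mixed. Then \eqref{gauss}, the inequality $\tau s-s^2/4\le\tau^2\le C$, and \eqref{plow} give $z^{(i)}\le(Ck^{-\eta})^{(\ell-1)A}e^{pA\ell}$. Therefore
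$$\mu(\mathcal D)^{1/A}\le(Ck^{-\eta})^{|I|}.$$

If all sites of $\Gamma$ are mixed, let $I_x$ be the union of the maximal vertical runs of mixed sites in column $x$ that meet $\Gamma$. For given sets $I_x$ and given labels we apply \eqref{chess} and the last bound. There are at most $4^d$ choices of labels per site. The sets $I_x$ are determined by the numbers of additional sites directly above and below each point of $\Gamma$. Summing the resulting geometric series proves \eqref{pei} for large $k$.

\subsubsection*{Step 5: The Peierls argument}
View the interior sites as a box in $\ZZ^d$; its sides are at least $M/2$. Adjacent sites cannot have types $0$ and $1$. Suppose that $x$ has type $1$ and $y$ has type $0$. Let $\mathcal C$ be the connected component of $x$ among the sites of type $1$, and consider the component of $y$ in the complement of $\mathcal C$. Its sites adjacent to $\mathcal C$ are mixed and separate $x$ from $y$. They form a set that is connected for the $\ell^\infty$ adjacency \cite[Lemma 2.1]{DP}.

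If this set has $n<M/4$ sites, it lies in a cube of side $n$. The complement of that cube in the box is connected, so the cube contains $x$ or $y$. There are thus at most $C_d^n$ such sets for $n<M/4$, and at most $M^dC_d^n$ for larger $n$. By \eqref{pei}, for large $k$,
$$\limsup_{M\to\infty}\EE_\mu(\varrho_0\varrho_1+\varrho_*)\le Ck^{-\eta}.$$
If $\max(\varrho_0,\varrho_1)<1-\delta$, then $\varrho_*\ge\delta/2$ or $\min(\varrho_0,\varrho_1)\ge\delta/2$. In either case $\varrho_0\varrho_1+\varrho_*\ge\delta^2/4$. For large $k$ this contradicts \eqref{nodom}, and the theorem is proved.\hfill$\Box$

\subsection*{Examples}
\begin{enumerate}
\item[(a)] Let $V(s)=s^2/2+g(s)$ with $g$ measurable and $|g|\le1$. Theorem~\ref{main} gives $D^2\sigma\ge\frac12$ for $\beta\le2^{-25}/d$. This includes step functions and $g(s)=\cos(s^2)$, to which neither \eqref{cdm} nor \eqref{cd} applies.
\item[(b)] Let $V(s)=s^2+a-\log(s^2+a)$ with $0<a<1$. Here $C_1=C_2=2$ and $B=a^{-1/2}$. Theorem~\ref{lip} gives $D^2f_M\ge M^d$ for $\beta\le a/(25d)$. The range stated in \cite{CDM} is $\beta\le\pi^2a^2/(1536d)$.
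\item[(c)] For the double well $V(s)=(|s|-1)^2$, Theorem~\ref{lip} gives $D^2f_M\ge M^d$ when $\beta\le1/(100d)$. For $V(s)=(s^2-1)^2$ and $d\ge2$, Theorem~\ref{class} shows that $\sigma$ is not uniformly convex at any temperature.
\end{enumerate}

\end{document}
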